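\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\sK}{\mathcal K^M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\zar}{\mathrm{zar}}
\newcommand{\nis}{\mathrm{nis}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\divf}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent{\bf STEP~#1.}}

\begin{document}
\title{Bloch's formula for 0-cycles on Noetherian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
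\maketitle

\begin{quote}\emph{Abstract.}
We prove Bloch's formula for 0-cycles with Milnor $K$-coefficients on every finite-dimensional Noetherian scheme with an ample line bundle, in the Zariski and Nisnevich topologies. The scheme may be non-reduced or of mixed characteristic. We deduce the formula for the Levine-Weibel Chow group and give a version for all separated Noetherian schemes. For cycles of positive dimension, we show that the formula already fails on varieties with two singular points.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper describes by 0-cycles the top cohomology of the Milnor $K$-theory sheaves on a Noetherian scheme. We first recall what is known, then state the results and sketch their proofs.

\subsection{Bloch's formula}
For a smooth variety $X$ of dimension $d$, the formula $\CH_0(X)\cong H^d(X,\sK_d)$ is Kato's version \cite{Ka} of the theorem of Bloch \cite{Bl} and Quillen \cite{Qu}. For singular $X$, one uses the Chow group of Levine and Weibel \cite{LW}, who proved the formula for curves. Collino \cite{Co} treated varieties with one singular point. The case of reduced surfaces is due to Pedrini-Weibel \cite{PW}, Levine \cite{Le1} and Binda-Krishna-Saito \cite{BKS}.

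For a reduced equidimensional quasi-projective scheme over an infinite perfect field, Gupta and Krishna \cite[Theorem~1.1]{GK} constructed a surjection
\[
\rho_X:\CH_0^{LW}(X)\to H^d_\nis(X,\sK_d).
\]
They proved it bijective when the field is algebraically closed and $X$ is affine, or projective and regular in codimension one. Ghosh and Krishna \cite{GhK} obtained the formula for projective varieties over finite fields which have isolated singularities or satisfy $R_3+S_4$. Levine's Riemann-Roch theorem \cite{Le3} implies that $(d-1)!$ kills the kernel of $\rho_X$.

Our main result needs no base field and no condition on the singularities, and it covers every weight $d+n\ge d$. A non-reduced scheme may have no regular point, so our 0-cycles are formed from subschemes $Z$ cut out by a system of parameters, with coefficients in $K^M_n(\sO_Z)$. Relations come from rational symbols on curves defined locally by $d-1$ equations. We write $\CH_0(X,Y;n)$ for the resulting group of cycles disjoint from $Y$ (see \S\ref{sec:chow}).

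\begin{thm}\label{thm:main}
Let $X$ be a Noetherian scheme of finite dimension $d\ge1$ with an ample line bundle. Let $Y\subset X$ be a nowhere dense closed subset, possibly empty. For every $n\ge0$, there are canonical isomorphisms
\[
\CH_0(X,Y;n)\xrightarrow{\cong}H^d_\zar(X,\sK_{d+n})\xrightarrow{\cong}H^d_\nis(X,\sK_{d+n}).
\]
\end{thm}

For reduced schemes and $n=0$, we recover the classical cycle group.

\begin{thm}\label{thm:LW}
Assume in addition that $X$ is reduced and $X\setminus Y$ is regular. Then
\[
\CH^{LW}_0(X,Y)\cong H^d_\zar(X,\sK_d)\cong H^d_\nis(X,\sK_d).
\]
\end{thm}

This applies to all reduced quasi-projective schemes over a field, over $\Z$, or over a complete local ring.

\subsection{Local cohomology and regular schemes}
Let $(A,\fm)$ be a Noetherian local ring of dimension $p\ge1$. Let $M(A)$ be the free abelian group on the parameter ideals of $A$, modulo the relations
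\[
[I,bc]=[I,b]+[I,c].
\]
Here $I$ has height $p-1$ and $p-1$ generators, $b,c\in\fm$, and $(I,bc)$ is $\fm$-primary.

\begin{thm}\label{thm:local}
The following hold for Zariski cohomology and $n\ge0$.
\begin{enumerate}
\item $M(A)\cong H^p_\fm(A,\sK_p)$.
\item $H^p_\fm(A,\sK_{p+n})\cong H^p_\fm(\widehat A,\sK_{p+n})$.
\item If $A$ is regular, then $K^M_n(A/\fm)\cong H^p_\fm(A,\sK_{p+n})$.
\end{enumerate}
\end{thm}

Part (3) is due to Kato \cite{Ka} in the smooth case. Here it includes ramified regular rings of mixed characteristic, for which no Gersten resolution is available.

\begin{cor}\label{cor:reg}
For every Noetherian scheme $X$ of finite dimension $d$ and every $m\ge d$, one has $H^d_\zar(X,\sK_m)\cong H^d_\nis(X,\sK_m)$. If $X$ is regular and $m=d$, this group is $\CH^d(X)$.
\end{cor}

\subsection{The remaining hypotheses}
The bound on the weight is needed, since $H^1_\zar(X,\Z)\ne H^1_\nis(X,\Z)$ for a nodal cubic. Theorem~\ref{thm:LW} fails without an ample line bundle, because there may be no Cartier curves. It can be repaired by allowing curves which have $d-1$ equations only generically. Their divisors are defined in \S\ref{sec:sep}.

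\begin{thm}\label{thm:sep}
Let $X$ be a separated Noetherian scheme of finite dimension $d\ge1$. Then $H^d(X,\sK_d)$ is the quotient of $\bigoplus_{x\in X^{(d)}}M(\sO_{X,x})$ by the elements $\divf(\fq,f)$, where $y\in X^{(d-1)}$, $\fq\subset\sO_{X,y}$ is a parameter ideal and $f\in(\sO_{X,y}/\fq)^\times$.
\end{thm}

Collino's theorem holds in every codimension, so one may hope to remove the restriction to 0-cycles as well. This is impossible, even for isolated singularities.

\begin{thm}\label{thm:counter}
For every $p\ge2$, there are a normal affine complex variety $X$ with exactly two singular points and a class in $H^p_\zar(X,\sK_p)$ which is non-zero in $H^p_\nis(N,\sK_p)$ for every open $N\supset X_{\rm sing}$. In particular, in neither topology is $H^p(X,\sK_p)$ generated by cycles which avoid $X_{\rm sing}$.
\end{thm}

These examples have large dimension. They do not decide the case of 1-cycles.

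\subsection{Outline of proofs}
As in \cite{GK}, we compute the top cohomology with the Cousin complex. The Gysin maps of \S\ref{sec:gysin} extend the argument of \cite[Proposition~3.4]{GK}. For injectivity, we construct an inverse map directly, in place of using Roitman's theorem or Chern classes.

In \S\ref{sec:proof}, we prove by a joint induction a presentation of the local cohomology and the global formula. The first gives the second in the same dimension. The second, applied to a punctured spectrum, gives the first in the next dimension. The induction raises $n$, so all weights must be treated together. Its key input is the reciprocity statement of \S\ref{sec:rec}. The last three sections prove the remaining theorems.

Several ideas come from earlier work. Our generators are modelled on the weak Euler class group \cite{BS}. The approximation of symbols follows \cite{KS} and \cite{Ke2}, and symbols with pairwise coprime entries are used in \cite{Ke1}. Section~\ref{sec:rec} and STEP~2 of \S\ref{sec:GL} are inspired by the passage from Mennicke symbols to reciprocity laws in \cite{BMS}. Theorem~\ref{thm:counter} adapts the obstruction of Atiyah and Hirzebruch \cite{AH}.

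\subsection{Notations}
Schemes, local rings and semi-local rings are Noetherian of finite dimension. We put $X_x=\Spec\sO_{X,x}$ and $\hgt(x)=\dim X_x$, and $X^{(p)}$ is the set of points of height $p$. We let $Q(A)$ be the product of the localizations of $A$ at its minimal primes. An ideal of a semi-local ring is \emph{open} if it contains a power of the Jacobson radical. Length is denoted by $\ell$. The family obtained from $b$ by omitting $b_i$ is written $b_{\hat\imath}$. Cohomology is Zariski unless stated otherwise.

\section{Preliminaries on 0-cycles and Milnor $K$-sheaves}
We collect the general position arguments and the facts about symbols used below, and define the cycle groups.

\subsection{General families}
A closed subscheme $Z\subset X$ is a \emph{parameter subscheme of codimension $r$} if, for each $z\in Z$, we have $\hgt(z)\ge r$ and the ideal of $Z$ in $\sO_{X,z}$ has $r$ generators. By Krull's theorem, $\dim\sO_{Z,z}=\hgt(z)-r$. The notion is therefore transitive.

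We use prime avoidance in the following form \cite[Theorem~124]{Kap}. If none of finitely many primes contains $cA+J$, then some element of $c+J$ lies in none of them.

A finite family in a local ring $(A,\fm)$ is \emph{general} if each prime $\fp\ne\fm$ contains at most $\hgt(\fp)$ of its members. We call $\fp\neq\fm$ \emph{critical} if equality holds. A critical prime is minimal over the members it contains, so there are finitely many. An element can be appended to a general family exactly when it avoids the critical primes. Every coset $c+\fm^N$ contains such an element.

\begin{lem}\label{lem:gen}
Let $(A,\fm)$ be local.
\begin{enumerate}
\item The ideal $I$ of a parameter subscheme of codimension $r$ is generated by a general family $a$ of length $r$. For any such $a$, a general family in $A/I$ has a lift $b$ with $(a,b)$ general.
\item Let $y$ be a prime of height $r$ and $\fq\subset A_y$ a parameter ideal. Then $\fq$ is generated by a general family of length $r$ in $A$. Up to order, any two such families are joined by a chain of such families in which one entry changes at a time.
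\end{enumerate}
\end{lem}
\begin{proof}
The critical primes of a family of length $<r$ have height $<r$. For (1), we can thus correct generators of $I$ successively by elements of $\fm I$. We correct the lifts successively by elements of $I$. This is possible because a critical prime containing $I$ is critical in $A/I$.

For (2), correct generators by elements of $y^N$, with $N\gg0$. Given two families $a,a'$, we find in the same way a third one $h$ such that any $r$ members of $(a,h)$, or of $(a',h)$, form a general family. Now apply the Steinitz exchange lemma in $\fq/y\fq$.
\end{proof}

\subsection{Symbols in dimension one}
The ring $K^M_*(A)$ is the tensor algebra of $A^\times$ modulo the Steinberg relations. If $A$ is local and $I\subset\fm$, then $K^M_*(A)\to K^M_*(A/I)$ is onto, and its kernel is generated by symbols with an entry in $1+I$ \cite[Lemma~1.3.1]{KS}.

If $Q$ is Artinian with infinite residue fields, then $K^M_2(Q)=K_2(Q)$ \cite[\S8]{vdK}. Hence $\{f,-f\}=0$ and symbols are skew-symmetric. As $K_2$ commutes with finite products and the relations in $K^M_*$ are quadratic, we also get $K^M_l(Q)=\bigoplus_\eta K^M_l(Q_\eta)$ for $l\ge1$. We need these facts only at non-closed points, whose residue fields are always infinite.

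Let $A$ be a semi-local ring with radical $J$ whose maximal ideals have height one. Assume that $A$ is local or has infinite residue fields. The elements which generate an open ideal form a monoid $\Sigma$, whose group completion is $Q(A)^\times$. For $l\ge1$, put
\[
H_l(A)=\operatorname{Coker}\big(K^M_l(A)\to K^M_l(Q(A))\big).
\]
We put $H_l=0$ for the zero ring.

\begin{lem}\label{lem:one}
Let $b_i\in\Sigma$.
\begin{enumerate}
\item If $u\in A^\times$ and $u\equiv1$ modulo $b_1\cdots b_{l-1}$, then $\{u,b_1,\dots,b_{l-1}\}=0$ in $H_l(A)$.
\item If $J^s\subset b_iA$ for all $i$, then $\{b_1,\dots,b_l\}\in H_l(A)$ depends only on the $b_i$ modulo $J^{ls+1}$.
\item $H_l(A)\cong H_l(\widehat A)\cong\bigoplus_xH_l(A_x)$, where $x$ runs over the maximal ideals.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (1) by induction on the number of non-units among the $b_i$. If there are none, the claim is clear. Let $b_1$ be a non-unit and put $c=b_2\cdots b_{l-1}$. It suffices to show that $\{u,e,b_2,\dots\}=0$ for $e\in\{c,cb_1\}$ and all units $u=1-ew$. By induction, we may assume that $e$ is not a unit.

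If $w$ is a unit, use $\{u,ew\}=0$ and the induction hypothesis for $\{u,w,b_2,\dots\}$. Otherwise choose a unit $v$ such that $1-ev$ and $w-v$ are units; in the local case $v=1$ works. Then $u=(1-ev)\big(1-e\frac{w-v}{1-ev}\big)$, and the previous case applies to both factors.

Part (2) follows from (1), one entry at a time. For (3), send a symbol over $\widehat A$ to the symbol of close approximations in $A$. By (2), this is well defined and multi-additive, and it kills symbols of units. To check the Steinberg relation, write $f=g/(g+h)$ and $1-f=h/(g+h)$, and approximate $g$ and $h$. This gives an inverse to $H_l(A)\to H_l(\widehat A)$. Finally, $\widehat A=\prod\widehat{A_x}$.
\end{proof}

\subsection{The Cousin complex}
Let $C^p(X,m)=\bigoplus_{x\in X^{(p)}}H^p_x(X,\sK_m)$, with the differential $\partial$ of the coniveau spectral sequence \cite[Chapter~IV]{Ha}. We write $\partial_x$ for its component at $x$. Since $H^q_x=0$ for $q>\hgt(x)$, we have
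\begin{equation}\label{eq:top}
H^d(X,\sK_m)=\operatorname{Coker}\big(C^{d-1}(X,m)\to C^d(X,m)\big)\quad\text{if }\dim X\le d.
\end{equation}
Put $C^{-1}(X_x,m)=K^M_m(\sO_{X,x})$. Applying \eqref{eq:top} to $X_x\setminus\{x\}$ gives
\begin{equation}\label{eq:coker}
H^p_x(X,\sK_m)=\operatorname{Coker}\big(C^{p-2}(X_x,m)\to C^{p-1}(X_x,m)\big)\quad\text{if }\hgt(x)=p\ge1.
\end{equation}
In particular, $H^1_x(X,\sK_m)=H_m(\sO_{X,x})$ if $\hgt(x)=1$ and $m\geq1$. The ring $K^M_*(\sO_{X,x})$ acts on the complexes $C^\bullet(X_x,*)$ from the right. Both formulas hold in the Nisnevich topology, with $X_x$ replaced by its henselization \cite[\S1]{KS}.

\subsection{The Chow groups}\label{sec:chow}
Let $\dim X\le d$ and let $Y$ be closed and nowhere dense. A \emph{parameter point} is a subscheme $Z=\Spec(\sO_{X,x}/\fq)$, with $x\in X^{(d)}$ and $\fq$ a parameter ideal. Put
\[
\sZ_0(X,Y;n)=\bigoplus_{Z\cap Y=\emptyset}K^M_n(\sO_Z).
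\]
Let $C$ be a parameter subscheme of codimension $d-1$ with no generic point in $Y$. The group $\sZ_0(C,C\cap Y;n)$, formed with $d=1$, is a subgroup of $\sZ_0(X,Y;n)$. If $t\in\sO_{C,x}$ defines $Z$, send $(Z,\beta)$ to $\{t,\tilde\beta\}\in H_{n+1}(\sO_{C,x})$, where $\tilde\beta$ lifts $\beta$. This is well defined by Lemma~\ref{lem:one}(1).

A cycle on $C$ is \emph{principal} if its image in $\bigoplus_xH_{n+1}(\sO_{C,x})$ is that of an element of $\bigoplus_{\eta\in C^{(0)}}K^M_{n+1}(\sO_{C,\eta})$. For $n=0$, this says that it is the divisor of a rational function. We let $\CH_0(X,Y;n)$ be the quotient of $\sZ_0(X,Y;n)$ by all principal cycles.

Suppose that $X$ is reduced and $X\setminus Y$ is regular. A \emph{Cartier curve} is a closed subscheme $C$ with generic points in $X^{(d-1)}\setminus Y$ which is defined by a regular sequence at each point of $C\cap Y$. The group $\CH_0^{LW}(X,Y)$ is the free abelian group on $X^{(d)}\setminus Y$ modulo the cycles
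\[
\divf_C(f)=\sum_{y\in C^{(0)}}\ell(\sO_{C,y})\divf\big(f|_{\overline{\{y\}}}\big),
\]
where $f$ is an invertible rational function on a Cartier curve $C$ which is a unit along $C\cap Y$. This is the definition of \cite{LW} and \cite{Le3}. For varieties over an infinite field, one may restrict to reduced curves, as is done in \cite{GK}; see \cite[Lemma~1.4]{Le2}.

\section{Gysin maps and the Bloch-Quillen map}\label{sec:gysin}
The cycle classes will come from the following construction. A map between Cousin complexes is \emph{pointwise} if it sends the summand at a point into the summand at the same point.

\begin{prop}\label{prop:gysin}
For each parameter subscheme $i:Z\to X$ of codimension $r$, there are pointwise chain maps
\[
i_*:C^\bullet(Z,m)\to C^{\bullet+r}(X,m+r).
\]
They are $K^M_*(\sO_{X,x})$-linear at $x$, and compatible with composition, localization and completion. If $r=1$ and $t$ defines $Z$ at a generic point $z$, then $i_*\beta=\partial_z\{t,\tilde\beta\}$ for $\beta\in K^M_m(\sO_{Z,z})$.
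\end{prop}
\begin{proof}
By \eqref{eq:coker} and induction, a pointwise chain map is determined by its degree zero part. For the same reason, a pointwise map in degree zero extends as soon as the induced map $K^M_m(\sO_{Z,z})\to H^{r+1}_z(X,\sK_{m+r})$ vanishes for every $z\in Z^{(1)}$. For $r=1$, the stated formula is well defined by Lemma~\ref{lem:one}(1), and the condition reads $\partial\partial\{t,\tilde\beta\}=0$.

For arbitrary $r$, work on $X_x$ and choose general generators $a_1,\dots,a_r$ of the ideal of $Z$. Compose the maps attached to the flag $V(a_1)\supset V(a_1,a_2)\supset\cdots$. We claim that the result does not depend on $a$. This can be checked in degree zero, so we may assume that $x$ is a generic point of $Z$. The map is then $\beta\mapsto[a]\tilde\beta$ for a class $[a]\in H^r_x(X,\sK_r)$.

When $r=2$, skew-symmetry gives
\[
0=\partial\partial\{a_1,a_2\}=[a_1,a_2]-[a_2,a_1].
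\]
Thus two consecutive steps of any flag can be interchanged, and $[a]$ is symmetric in $a$. Replacing $a_r$ by another generator modulo $a_1,\dots,a_{r-1}$ leaves the flag unchanged. The claim follows from Lemma~\ref{lem:gen}(2), and the maps on the various $X_x$ glue.

Compatibility with composition follows from Lemma~\ref{lem:gen}(1). Flat pull-back preserves the coniveau filtration, so completion induces a map of Cousin complexes. Linearity and the other compatibilities need only be checked for $r=1$ in degree zero, where they are clear.
\end{proof}

For a parameter ideal $\fq$ at $x\in X^{(r)}$, we write $[\fq]=i_*(1)\in H^r_x(X,\sK_r)$ and $[\fq]\beta=i_*\beta$. We call these \emph{parameter classes}. The assignment $(Z,\beta)\mapsto[\fq]\beta$ sends a principal cycle on a curve $i:C\to X$ to an element $i_*\partial\alpha=\partial i_*\alpha$. We obtain the Bloch-Quillen map
\[
\rho_X:\CH_0(X,Y;n)\to H^d(X,\sK_{d+n}).
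\]

Let $A$ be local of dimension $p\ge1$, and let $a$ be a general family of length $p-1$. If $b=(b_0,\dots,b_n)$ and all ideals $(a,b_i)$ are open, we write $[a\,|\,b]\in H^p_\fm(A,\sK_{p+n})$ for the Gysin image of $\{b\}\in H_{n+1}(A/(a))$. For a general family $(a_1,\dots,a_{p-2},b_0,\dots,b_{n+1})$, the identity $\partial\partial\{b\}=0$ on $V(a)$ gives
\begin{equation}\label{eq:rec}
\sum_i(-1)^i[a,b_i\,|\,b_{\hat\imath}]=0.
\end{equation}

\section{Reciprocity on a two-dimensional local ring}\label{sec:rec}
We show that a reciprocity law for symbols with pairwise coprime entries extends to all symbols. Let $R$ be a local ring of dimension two. The letters $x,y$ denote primes of height one. For a finite non-empty set $S$ of such primes, $R_S$ is the semi-local ring at $S$.

\begin{lem}\label{lem:glue}
Let $P$ be a finite set of non-maximal primes which is disjoint from $S$ and contains the minimal primes.
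\begin{enumerate}
\item An open principal ideal of $R_S$ has a generator in $R$ which avoids $P$. Any two generators differ by a unit of $R_S$.
\item Let $g,g'\in R$ avoid $P$, and let $g'=ug$ with $u\in R_S^\times$. Then $g'w=gw'$ for some $w,w'\in R$ which avoid $P\cup S$ and satisfy $w'/w=u$ in $R_S$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), correct a generator by an element of $(\prod_{x\in S}x)^N$. If $h'=ah$ and $h=bh'$, then $1-ab$ kills $h$, and some $a+\lambda(1-ab)$ is a unit by prime avoidance. For (2), the open subsets $\Spec R_S$ and $P$ cover the semi-local scheme $P\cup S$. The units $u$ and $g'/g$ on them glue, and we clear denominators.
\end{proof}

Fix $l\ge2$ and an abelian group $G$. Suppose given homomorphisms
\[
\psi_y(t;-):K^M_{l-1}(R_y/t)\to G
\]
for all $y$ and all open principal ideals $tR_y$, equal to zero if $t$ is a unit. Assume that $\psi_y(tt';\beta)=\psi_y(t;\beta)+\psi_y(t';\beta)$ for $\beta\in K^M_{l-1}(R_y)$.

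Let $b=(b_1,\dots,b_l)$ avoid the minimal primes. Put $\tau_y(b)=(-1)^{i-1}\psi_y(b_i;\{b_{\hat\imath}\})$ if $b_i$ is the only entry in $y$, and $\tau_y(b)=0$ if no entry lies in $y$.

\begin{prop}\label{prop:key}
Assume that $\sum_y\tau_y(b)=0$ for every general family $b$ of length $l$. Then there are homomorphisms $\theta_y:H_l(R_y)\to G$ such that $\theta_y\{t,\beta\}=\psi_y(t;\beta)$, and $\sum_y\theta_y(\alpha)=0$ for all $\alpha\in K^M_l(Q(R))$.
\end{prop}
\begin{proof}
Fix $S$ and put $B=R_S$. Call a family \emph{$S$-general} if it avoids the minimal primes and no $y\notin S$ contains two of its members. For such a family of length $l$, put
\[
\sigma(b)=\sigma_S(b)=-\sum_{y\notin S}\tau_y(b).
\]

\step1 The function $\sigma$ is skew-symmetric and additive in each entry. By hypothesis,
\begin{equation}\label{eq:unit}
\sigma(b)=\sum_{x\in S}\psi_x(b_1;\{b_2,\dots,b_l\})\quad\text{if }b_2,\dots,b_l\in B^\times.
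\end{equation}
Suppose that $e=g+h$ and that $(e,g,h,c)$ is $S$-general, with $c$ of length $l-2$. Then
\begin{equation}\label{eq:st}
\sigma(g,h,c)-\sigma(e,h,c)=\sigma(g,e,c)-\sigma(e,-1,c).
\end{equation}
Indeed, each $\tau_y$ with $y\notin S$ satisfies this identity. If $y$ contains $e$, $g$ or $h$, use respectively $h\equiv-g$, $h\equiv e$ or $g\equiv e$ modulo that element. If $y$ contains an entry of $c$, use $\{g/e,h/e\}=0$ and $\{e,e\}=\{e,-1\}$.

\step2 Let $c=(c_1,\dots,c_{l-1})$, and let $(g,c)$ and $(g',c)$ be $S$-general. Suppose that $g'=ug$, where $u\in B^\times$ and $u\equiv1$ modulo $c_1\cdots c_{l-1}$. We claim that $\sigma(g,c)=\sigma(g',c)$.

By Lemma~\ref{lem:glue}(2), we may assume that $g,g'\in B^\times$. We use induction on the number of $c_j$ which are not units in $B$. If there is at most one, the claim follows from \eqref{eq:unit}. Otherwise let $c_1$ be a non-unit, and put $c'=(c_2,\dots,c_{l-1})$ and $\pi=c_2\cdots c_{l-1}$.

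Let $e,e'\in R$ be units of $B$, congruent modulo $\pi B$, with $(e,c')$ and $(e',c')$ both $S$-general. For an open principal ideal $I\subset B$, put
\[
D(e,e';I)=\sigma(e',h,c')-\sigma(e,h,c'),
\]
where $h$ is a generator of $I$ for which both terms are defined. By induction, this difference is zero if $h\in B^\times$. By Lemma~\ref{lem:glue}, it is therefore independent of $h$. It is additive in $I$. So it suffices to prove that $D(g,g';I)=0$ for $I=\pi B$ and for $I=c_1\pi B$. In both cases, $g'-g\in I\subset\pi B$.

Let $P$ consist of the minimal primes and the $y\notin S$ which contain $gg'\pi$. Choose a generator $h$ of $I$ which avoids $P$, and an element $z$ of the maximal ideal of $R$ which avoids $P\cup S$. The powers of $z$ are distinct modulo each prime in $P\cup S$. Hence, for $k\gg0$, the element $e=g+z^kh$ avoids $P\cup S$, and both $e-g$ and $e-g'$ avoid $P$ and generate $I$. Applying \eqref{eq:st} to $e=g+(e-g)$ gives
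\[
D(e,g;I)=\sigma(g,e,c')-\sigma(e,-1,c').
\]
The same holds for $g'$. Subtracting, we get $D(g,g';I)=D(g,g';eB)=0$, since $e\in B^\times$. This proves the claim.

\step3 Put $J=\prod_{x\in S}x$. Let $b_1,\dots,b_l\in R$ each generate an open ideal of $B$. By prime avoidance, $b$ is congruent modulo $J^N$ to an $S$-general family. For $N\gg0$, any two such families have the same value of $\sigma$. To see this, choose a third one which is $S$-general together with each of them, and exchange one entry at a time using STEP~2. We define $\sigma(b)$ to be this value.

The extended function is skew-symmetric and multi-additive, and satisfies \eqref{eq:unit}. It also satisfies \eqref{eq:st}. Indeed, first approximate $(g,c)$ by an $S$-general family. Then replace $h$ by $h+z^k$ with $k\gg0$, where $z\in J^N$ avoids the minimal primes and the $y\notin S$ containing an entry of $(g,c)$.

By group completion, $\sigma$ extends to $(Q(B)^\times)^l$. If $f$ and $1-f$ are units, write $f=g/e$ and $1-f=h/e$ with $e=g+h$. Then \eqref{eq:st} says that
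\[
\sigma(f,1-f,c)=\sigma(e,-e,c).
\]
The right side is additive in $e$, by skew-symmetry. It is also unchanged on replacing $(g,h,e)$ by $(ge,he,e^2)$, so it is zero. By \eqref{eq:unit}, $\sigma$ kills symbols of units of $B$. We thus get a homomorphism $\sigma_S:H_l(B)\to G$.

\step4 Put $\theta_x=\sigma_{\{x\}}$. The formula for $\theta_x\{t,\beta\}$ is \eqref{eq:unit}. By Lemma~\ref{lem:one}, $H_l(R_S)=\bigoplus_{x\in S}H_l(R_x)$, and the summand at $x$ is generated by symbols of $\{x\}$-general families which avoid $S\setminus\{x\}$. On these, $\sigma_S$ and $\sigma_{\{x\}}$ agree by definition. Hence $\sigma_S=\sum_{x\in S}\theta_x$.

Now let $b\in R^l$ avoid the minimal primes. Take $S$ to include every $y$ containing an entry of $b$. Then $b$ is $S$-general and $\sum_y\theta_y\{b\}=\sigma_S(b)=0$. These symbols generate $K^M_l(Q(R))$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
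We formulate a local and a global statement and prove them together.

\subsection{The two statements}\label{sec:two}
A \emph{dense system} for a local ring $(A,\fm)$ consists of a set $E$, a ``value'' map $E\to A$, and a class of finite families in $E$, called \emph{allowed}. We require the following.
\begin{itemize}
\item The empty family is allowed, as are permutations and subfamilies of allowed families.
\item The values of an allowed family form a general family.
\item Given finitely many allowed families, $c\in A$ and $N\ge1$, some element with value in $c+\fm^N$ can be appended to each of them.
\end{itemize}
The basic example is $E=A$ with all general families. We use the same letter for an element and its value. For $p\geq1$, the local statement is the following.

\medskip\noindent$(L_p)$ \emph{Let $A$ be local of dimension $p$ with a dense system, and let $n\ge0$. The classes $[a\,|\,b]$ with $(a,b)$ allowed generate $H^p_\fm(A,\sK_{p+n})$. Suppose given homomorphisms $\Psi_a:H_{n+1}(A/(a))\to G$ for the allowed $a$ of length $p-1$, independent of the order of $a$. Put $\Psi(a\,|\,b)=\Psi_a\{b\}$. If $p\ge2$, assume that
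\begin{equation}\label{eq:Psi}
\sum_i(-1)^i\Psi(a,b_i\,|\,b_{\hat\imath})=0
\end{equation}
for all allowed $(a_1,\dots,a_{p-2},b_0,\dots,b_{n+1})$. Then a homomorphism $\Phi:H^p_\fm(A,\sK_{p+n})\to G$ induces all the $\Psi_a$ through the Gysin maps.}\medskip

For the global statement, let $X$ be open in $\Proj\Gamma$ for a graded ring $\Gamma$, and assume that $\Gamma_1$ has no common zero on $X$. Every scheme with an ample line bundle has this form. Homogeneous elements of $\Gamma$ will be called \emph{forms}.

Prime avoidance now reads as follows. Let $J\subset\Gamma$ be a homogeneous ideal, $P\subset X$ a finite set, and $k\gg0$. A form of degree $k$ with no zero on $P\cap V(J)$ can be corrected by an element of $J_k$ to have no zero on $P$. Indeed, order $P$ so that no point is a specialization of an earlier one. At each point in turn, add if necessary an element of $J_k$ which vanishes at the earlier points but not at this one.

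Let $Y\subset X$ be closed and nowhere dense. Put $\nu(z)=\hgt(z)$ for $z\notin Y$ and $\nu(z)=\hgt(z)-1$ for $z\in Y$. A family of forms is \emph{general} on an open set if at most $\nu(z)$ of its members vanish at each point $z$ of that set. The \emph{critical} points, where equality holds, are finite in number. Indeed, each is a generic point of the zero locus of a subfamily, or of its intersection with $Y$. A \emph{complete intersection curve} is the zero scheme of $d-1$ forms which are general on $X$.

\medskip\noindent$(G_d)$ \emph{For all such $(X,Y)$ with $\dim X\le d$ and all $n\ge0$, the map $\sZ_0(X,Y;n)\to H^d(X,\sK_{d+n})$ is onto. Its kernel is generated by the principal cycles on complete intersection curves.}\medskip

Statement $(L_1)$ follows from Lemma~\ref{lem:one}(2). The next two subsections therefore prove $(L_p)$ and $(G_d)$ for all $p,d\geq1$.

\subsection{$(L_1),\dots,(L_d)$ imply $(G_d)$}\ \par
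\step1 Let $x\in X^{(p)}$ with $1\le p\le d$. Let $E_x$ be the set of triples of forms $(s,t',t)$ such that $t,t'$ do not vanish at $x$ and $\deg(st')=\deg t$. The value of the triple is $st'/t\in\sO_{X,x}$. We call $s,t',t$ its \emph{factors}, with exponents $\epsilon=1,1,-1$. A family of triples is allowed if the products $st't$ are general on $X\setminus\overline{\{x\}}$.

This is a dense system. Indeed, write $c=s/t$ with forms of large degree, and correct $s$ and $t$ by elements of the $N$-th power of the homogeneous prime of $x$, so that they avoid the critical points.

\step2 We claim that for $1\le p\le d$ and $m\ge p$, the group $C^p(X,m)$ is generated by boundaries and by parameter classes at points outside $Y$.

By $(L_p)$, the summand at $x$ is generated by classes $[a\,|\,f]$ with $(a,f)$ allowed in $E_x$. The first factors of $a_1,\dots,a_{p-1}$ define a parameter subscheme $i:W\to X$, and $\{f\}\in C^0(W,m-p+1)$. The component of $\partial i_*\{f\}$ at $x$ is $[a\,|\,f]$. At any other $z\in W\cap X^{(p)}$, at most one $f_j$ has a vanishing factor, and none does if $z\in Y$. The component at $z$ is thus a sum of parameter classes, and it is zero if $z\in Y$. This proves the claim.

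Surjectivity in $(G_d)$ follows. This completes the case $d=1$, where $X$ itself is a complete intersection curve. Let $d\ge2$, and let $G$ be the quotient of $\sZ_0(X,Y;n)$ by the principal cycles on complete intersection curves. For each such curve $C$, statement $(G_1)$ provides a map
\[
\gamma_C:C^1(C,n+1)\to H^1(C,\sK_{n+1})\to G.
\]

\step3 Fix $x\in X^{(d)}$. The first factors of an allowed family $a$ of length $d-1$ define a complete intersection curve $C$, because $\nu(x)\ge d-1$. Let $\Psi_a$ be the restriction of $\gamma_C$ to the summand at $x$.

We verify \eqref{eq:Psi} for an allowed family $(a_1,\dots,a_{d-2},f_0,\dots,f_{n+1})$. Let $W$ be defined by the first factors of $a$. For each factor $g$ of $f_i$, the scheme $C_g=W\cap V(g)$ is a complete intersection curve. As $\gamma_{C_g}$ kills boundaries,
\[
\sum_{z\in X^{(d)}}\ \sum_i\ \sum_{g\text{ factor of }f_i}(-1)^i\epsilon(g)\,\gamma_{C_g}\big(\partial_z\{f_{\hat\imath}\}\big)=0.
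\]
The terms with $z=x$ give the left side of \eqref{eq:Psi}.

At a point $z\ne x$ of $W$, at most two of the $f_i$ have vanishing factors. If at most one does, the terms at $z$ are zero. Suppose that $f_i$ and $f_j$ do, with $i<j$. Then $z\notin Y$. Trivialize $\sO(1)$ at $z$ and expand the symbols. Vanishing factors $g$ of $f_i$ and $g'$ of $f_j$ cut out a parameter point $Z$ on $W$ at $z$. The cycle $\epsilon(g)\epsilon(g')(Z,\{f_{\hat\imath\hat\jmath}\})$ occurs with sign $(-1)^{i+j-1}$ from $C_g$, and with sign $(-1)^{i+j}$ from $C_{g'}$. So the terms at $z$ cancel.

Applying $(L_d)$ at every $x$, we obtain $\Phi:C^d(X,d+n)\to G$.

\step4 We have $\Phi\circ i_*=\gamma_C$ for every complete intersection curve $i:C\to X$. Indeed, at any $x$, the defining forms of $C$ extend to an allowed family of triples by prime avoidance.

Let $y\notin Y$ have height $r\in\{d-1,d\}$, and let $\fq$ be a parameter ideal at $y$. Then $\fq$ is generated by $r$ forms which are general on $X$. To see this, correct generators successively by elements of a high power of the prime of $y$. This is possible since $\nu\ge r$ on $\overline{\{y\}}$, while $\nu<r$ at the critical points to be avoided.

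For $r=d$, it follows that each parameter point $Z$ outside $Y$ is a parameter point of a complete intersection curve. Hence $\Phi([\fq]\beta)=(Z,\beta)$. For $r=d-1$, it follows that $\Phi\partial([\fq]\beta)=\gamma_C(\partial\beta)=0$ for a suitable $C$. By STEP~2 with $p=d-1$, we conclude that $\Phi\partial=0$. So $\Phi$ descends to a left inverse of $G\to H^d(X,\sK_{d+n})$. This proves $(G_d)$.

\subsection{$(G_{p-1})$ implies $(L_p)$ for $p\geq2$}\label{sec:GL}\ \par
\step1 We first extend $\Psi$ to all general families. Let $a$ be general of length $p-1$, and let the ideals $(a,b_i)$ be open. We claim that $\Psi(a'\,|\,b')$ is constant for $(a',b')$ close to $(a,b)$ with $a'$ allowed.

By Nakayama's lemma, an inclusion $\fm^s\subset(a,b_i)$ survives changes modulo $\fm^{s+1}$. By Lemma~\ref{lem:one}(2), $\Psi(a'\,|\,b')$ is therefore independent of $b'$ near $b$, uniformly in $a'$. So we may assume that $(a,b)$ is general. Choose $s$ such that any $p$ of its members generate an ideal containing $\fm^s$, and work modulo $\fm^{(n+1)s+1}$.

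For an allowed family $(a^\circ,c,b')$ with $a^\circ$ of length $p-2$, equation \eqref{eq:Psi} reads
\begin{equation}\label{eq:swap}
\Psi(a^\circ,c\,|\,b')=\sum_{i=0}^n(-1)^i\Psi(a^\circ,b'_i\,|\,c,b'_{\hat\imath}).
\end{equation}
Let $(a^\circ,c)$ and $(a^\circ,c')$ be allowed families congruent to $a$. Choose $b'\equiv b$ extending both. By Lemma~\ref{lem:one}(2), the right side of \eqref{eq:swap} is the same for $c$ and $c'$. Given any two allowed families congruent to $a$, choose a third one which can be appended to both, and exchange one entry at a time. The claim follows.

Define $\Psi(a\,|\,b)$ to be this constant value. It is locally constant in $(a,b)$ and symmetric in $a$, and it satisfies \eqref{eq:Psi} for all general families. In the variable $b$, it inherits from the $\Psi_{a'}$ multi-additivity, the Steinberg relation and vanishing on units. It depends only on $b$ modulo $(a)$, since $b_i+\sum\lambda_ja_j$ is approximated by $b_i+\sum\lambda_ja'_j$. We thus have homomorphisms $\Psi_a$ for all general $a$.

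By \eqref{eq:swap}, applied after a small change of $b$, the function $\Psi(a^\circ,c\,|\,b)$ depends only on $c$ modulo $(a^\circ)$ and satisfies
\begin{equation}\label{eq:add}
\Psi(a^\circ,cc'\,|\,b)=\Psi(a^\circ,c\,|\,b)+\Psi(a^\circ,c'\,|\,b).
\end{equation}

\step2 Let $T=\Spec A\setminus\{\fm\}$, viewed as an open subset of $\Proj A[t]$. We define $\psi:\sZ_0(T,\emptyset;n+1)\to G$. Let $\fq$ be a parameter ideal at $y\in T^{(p-1)}$, and choose a general family $a$ which generates it. Then $K^M_{n+1}(A_y/\fq)$ is a summand of $K^M_{n+1}(Q(A/(a)))$, and we put $\psi(\fq,\beta)=\Psi_a(\beta)$.

We check that this is independent of $a$. By Lemma~\ref{lem:gen}(2), it suffices to compare $(a^\circ,c)$ with $(a^\circ,c')$. Apply Lemma~\ref{lem:glue} to $R=A/(a^\circ)$ and $S=\{y\}$. We get $cw'=c'w$ in $R$, where $w,w'$ avoid $y$ and the minimal primes. By Lemma~\ref{lem:gen}(1), we can lift them so that $(a^\circ,w)$ and $(a^\circ,w')$ are general.

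Let $\beta$ be a symbol. Extend its entries by $1$ at the other generic points of $R/(cw')$. The extended symbol is trivial on $R/(w)$ and on $R/(w')$. So \eqref{eq:add} gives
\[
\Psi_{(a^\circ,c)}(\beta)=\Psi_{(a^\circ,cw')}(\beta)=\Psi_{(a^\circ,c'w)}(\beta)=\Psi_{(a^\circ,c')}(\beta).
\]

\step3 A non-empty complete intersection curve on $T$ is the punctured spectrum of a ring $R=A/(a^\circ)$ as above. The restriction of $\psi$ to its parameter points satisfies the hypotheses of Proposition~\ref{prop:key}, with $l=n+2$. Additivity is \eqref{eq:add}, applied to symbols extended by $1$ away from $y$. The relation $\sum_y\tau_y(b)=0$ is \eqref{eq:Psi}, after lifting $b$ by Lemma~\ref{lem:gen}(1). Hence $\psi$ sends the principal cycle attached to $\alpha$ to $\sum_y\theta_y(\alpha)=0$.

By $(G_{p-1})$, the map $\psi$ descends to
\[
\Phi:H^p_\fm(A,\sK_{p+n})=H^{p-1}(T,\sK_{p+n})\to G,
\]
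and $\Phi[a\,|\,b]=\Psi(a\,|\,b)$ by construction. The surjectivity in $(G_{p-1})$ shows that the classes $[a\,|\,b]$ with $a$ general generate. By \eqref{eq:rec}, STEP~1 applies to $[a\,|\,b]$ itself with the basic dense system, so this function is locally constant. The allowed classes therefore generate. This proves $(L_p)$.

\subsection{Completion and the Nisnevich topology}
The first isomorphism of Theorem~\ref{thm:main} follows from $(G_d)$, since $\rho_X$ kills all principal cycles.

For Theorem~\ref{thm:local}(1), the parameter classes define a map $M(A)\to H^p_\fm(A,\sK_p)$. Apply $(L_p)$ with $n=0$, $G=M(A)$ and $\Psi(a\,|\,b)=[a,b]$, where the unit ideal has class zero. Equation \eqref{eq:Psi} holds trivially, and we get an inverse.

For (2), the general families of $A$ form a dense system for $\widehat A$. By Lemma~\ref{lem:one}(3), we have maps
\[
\Psi_a:H_{n+1}(\widehat A/(a))\cong H_{n+1}(A/(a))\to H^p_\fm(A,\sK_{p+n}).
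\]
They satisfy \eqref{eq:Psi} by \eqref{eq:rec}. The map given by $(L_p)$ is inverse to the pull-back, as one checks on the generators $[a\,|\,b]$.

Finally, we claim that the Zariski and Nisnevich groups $H^p_x(X,\sK_m)$ agree when $\hgt(x)=p\le m$. This is clear for $p=0$. For $p\ge1$, part (2) lets us replace $\sO_{X,x}$ by its henselization, and the claim follows from \eqref{eq:coker} by induction on $p$. Now \eqref{eq:top} gives the first assertion of Corollary~\ref{cor:reg}. This finishes the proof of Theorem~\ref{thm:main}.\qed

\section{Regular points and the Levine-Weibel Chow group}
We now compute the local cohomology at a regular point and deduce Theorem~\ref{thm:LW}.

\subsection{Proof of Theorem~\ref{thm:local}(3)}
On an excellent scheme, the Milnor $K$-groups of the residue fields form a complex under the residue maps, and norms make it covariant for finite morphisms (\cite[Proposition~1]{Ka}, \cite[\S49]{EKM}). We call it Kato's complex. We normalize the residue so that $\{\pi,u_1,\dots,u_n\}$ maps to $\{\bar u_1,\dots,\bar u_n\}$.

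Let $k=A/\fm$. We show by induction on $p$ that $\beta\mapsto[\fm]\beta$ is bijective and that, for excellent $A$, these bijections identify $\partial$ with Kato's differential. For $p=1$, the residue is an inverse. Let $p\ge2$. If $A$ is excellent, Kato's differential defines a left inverse by \eqref{eq:coker} and induction. By Theorem~\ref{thm:local}(2), both assertions will follow once we prove surjectivity for complete $A$.

Let $y$ be a prime of height $p-1$. The normalization $V$ of $A/y$ is a discrete valuation ring, finite over $A$. Choose a surjection $A[T_1,\dots,T_r]\to V$, and let $(B,\mathfrak n)$ be the completion of the polynomial ring at the closed point of $\Spec V$. Then $B$ is regular of dimension $q=p+r$, and $\bar B=B/\fm B$ is regular of dimension $r$.

Call a regular system of parameters $c=(c_1,\dots,c_q)$ of $B$ \emph{good} if its image in $\bar B$ is general. As $q-2\ge r$ and $A$ is complete, any $q-2$ members of a good system define a regular surface which is finite over $A$. Fix a family $u$ of $n$ units of $B$. Push forward the symbol $\{c_q,u\}$ from the curve $V(c_1,\dots,c_{q-1})$, and let $\langle c\rangle$ be its boundary in $H^p_\fm(A,\sK_{p+n})$.

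Consider the surface $V(c_1,\dots,c_{q-2})$. The boundary of $\{c_{q-1},c_q,u\}$ on it shows that $\langle c\rangle$ is symmetric in $c$. The boundary of $\{c_{q-1},v,u\}$, for a unit $v$, shows that $\langle c\rangle$ does not depend on $c_q$. Given good systems $c,c'$, choose $h\equiv c'$ modulo $\mathfrak n^2$ such that $(c,h)$ and $(c',h)$ are general in $\bar B$. Steinitz exchange in $\mathfrak n/\mathfrak n^2$ gives $\langle c\rangle=\langle h\rangle=\langle c'\rangle$.

Let $\mathfrak P$ define a regular curve in $\Spec B$ which is not contained in $\Spec\bar B$. Then $\mathfrak P=(c_1,\dots,c_{q-1})$ for a good system $c$: correct generators by elements of $\mathfrak n\mathfrak P$, and $c_q$ by an element of $\mathfrak n^2$. This applies to $\Spec V$. It also applies to the curve $V(t_1,\dots,t_{p-1},w_1,\dots,w_r)$, where $t$ is a regular system of parameters of $A$ and $w$ lifts one of $\bar B$.

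The second curve lies over $\Spec A/(t_1,\dots,t_{p-1})$. So $\langle c\rangle\in[\fm]K^M_n(k)$, by the case $p=1$ and Proposition~\ref{prop:gysin}. On the first curve, the symbols $\{\pi,u\}$, with $\pi$ any uniformizer of $V$, generate $K^M_{n+1}(k(y))$. This proves surjectivity.\qed

\medskip
For a regular local ring $A$ of dimension $p$, a parameter ideal $\fq$, a prime $y$ of height $p-1$ and $f\in A\setminus y$, we deduce that
\begin{equation}\label{eq:length}
\partial([yA_y]\{f\})=\ell(A/(y,f))[\fm],\qquad[\fq]=\ell(A/\fq)[\fm].
\end{equation}
For excellent $A$, the first formula describes Kato's differential. The second follows from it by induction and additivity of lengths \cite[Lemma~A.2.7]{Fu}. The general case follows by completion and the same lemma. With \eqref{eq:top}, this completes the proof of Corollary~\ref{cor:reg}.

\subsection{Proof of Theorem~\ref{thm:LW}}
We keep the notation of \S\ref{sec:two}. A complete intersection curve need not be a Cartier curve, since $X$ need not be Cohen-Macaulay. The following moving lemma, in the spirit of \cite{Le2}, deals with this.

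\begin{lem}\label{lem:move}
Let $e\ge1$, and let $W\subset X$ be regularly embedded of codimension $d-e$, with no associated point in $Y$. There is $\xi_W\in\CH^{LW}_0(X,Y)$ such that, for all forms $s_1,\dots,s_e$ general on $(W,W\cap Y)$, the class $\langle s_1,\dots,s_e\rangle$ of $W\cap V(s_1,\dots,s_e)$ is $(\prod\deg s_i)\xi_W$.
\end{lem}
\begin{proof}
The class is symmetric. It is multi-additive because $W\setminus Y$ is Cohen-Macaulay. If $e=1$, then $W$ is a Cartier curve, so $\langle s\rangle$ depends only on $\deg s$. As all large degrees occur, this proves the assertion.

Let $e\ge2$. Let $P$ consist of the generic points of $W$ and the points of $W\cap Y$ at which $W$ has depth one. This set is finite, since the latter are associated points of any Cartier divisor on $W$ containing $W\cap Y$. Call a form $g$ \emph{regular} if it has no zero on $P$. Then $W\cap V(g)$ satisfies the hypothesis for $e-1$, and induction gives a class $\xi_g$.

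If $g,g'$ are regular and $(g,g')$ is general, then $(\deg g')\xi_g=(\deg g)\xi_{g'}$. To see this, complete the pair to a general family with forms of degree $k\gg0$, and then with forms of degree $k+1$.

Given finitely many regular forms $g$, choose regular $g',g''$ of consecutive degrees which can be appended to each of them. Then $\xi_g=(\deg g)(\xi_{g''}-\xi_{g'})$ for all these $g$. If we always include two fixed regular forms of consecutive degrees, then $\xi_W=\xi_{g''}-\xi_{g'}$ is independent of all choices. This proves the formula when $s_1$ is regular.

In general, choose a regular $t$ of large degree with $(t,s_2,\dots,s_e)$ general. The forms $s_1t,s_2,\dots,s_e$ have no common zero on $P$. By prime avoidance, there is a regular $g\equiv s_1t$ modulo $(s_2,\dots,s_e)$ with $(g,s_2,\dots,s_e)$ general. Then $\langle s_1,s_2,\dots\rangle=\langle g,s_2,\dots\rangle-\langle t,s_2,\dots\rangle$, and the formula follows.
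\end{proof}

Let $C$ be a Cartier curve and let $f$ be a unit along $C\cap Y$. Consider the element $\sum_y\ell(\sO_{C,y})[\fm_y]\{f\}$ of $C^{d-1}(X,d)$. By \eqref{eq:length}, its boundary outside $Y$ is $\divf_C(f)$. On $X_x$ with $x\in C\cap Y$, it equals $i_*\{f\}$, so its boundary at $x$ vanishes. Hence $x\mapsto[\fm_x]$ defines a map
\[
\CH^{LW}_0(X,Y)\to H^d(X,\sK_d).
\]

By $(G_d)$ and \eqref{eq:length}, this map is onto. For the same reason, its kernel is generated by cycles $\divf_C(f)$, where $C=V(s_1,\dots,s_{d-1})$ is a complete intersection curve and $f$ is a unit along $C\cap Y$. Write $f=s/t$, with forms of equal large degree having no zero on $C^{(0)}\cup(C\cap Y)$. Correct them modulo $(s_1,\dots,s_{d-1})$ so that each extends this family to a general one. Lemma~\ref{lem:move} for $W=X$ gives
\[
\divf_C(f)=\langle s_1,\dots,s_{d-1},s\rangle-\langle s_1,\dots,s_{d-1},t\rangle=0
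\]
in $\CH^{LW}_0(X,Y)$.\qed

\section{Schemes without an ample line bundle}\label{sec:sep}
We first define $\divf(\fq,f)$. Let $x\in X^{(d)}$ be a specialization of $y$. Choose a general family $a$ in $\sO_{X,x}$ which generates $\fq$ at $y$. Extend $f$ by $1$ to a unit of $Q(\sO_{X,x}/(a))$, and write it as $b/c$. The component of $\divf(\fq,f)$ at $x$ is $[a,b]-[a,c]$. Under Theorem~\ref{thm:local}(1), this is $\partial_x([\fq]\{f\})$, so it does not depend on the choices.

\subsection{Proof of Theorem~\ref{thm:sep}}
By \eqref{eq:top}, it suffices to show that $C^{d-1}(X,d)$ is generated by boundaries and parameter classes. This is trivial for $d=1$. For $d\geq2$, statement $(L_{d-1})$ shows that the summand at $y$ is generated by elements
\[
\xi=\partial_y([\fr]\{f,g\}),
\]
where $\fr$ is a parameter ideal at some $z\in X^{(d-2)}$. Let $W$ be the scheme-theoretic closure of $\Spec(\sO_{X,z}/\fr)$. There is a finite set $S\subset W\cap X^{(d-1)}$ containing $y$ such that, at all other points of $W\cap X^{(d-1)}$, the scheme $W$ is a parameter subscheme and $g$ is a unit.

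For $y'\in S$, the element $\partial_{y'}([\fr]\{u,g\})$ vanishes when $u$ is close to $1$ in $\sO_{W,y'}$. Indeed, choose a general family $a$ at $y'$ generating $\fr$. Some element of $\sO_{X,y'}/(a)$ is a unit at $z$ and zero at the other generic points. It generates an open ideal of $\sO_{W,y'}$. So $u$, extended by $1$, comes from a unit of $\sO_{X,y'}/(a)$ close to $1$, and Lemma~\ref{lem:one}(1) applies.

The points of $S$ have height one on the separated scheme $W$, so they lie in an affine open subset \cite[Tag~09NN]{St}. By the Chinese remainder theorem, there is $f'$ such that $f'/f$ is close to $1$ at $y$ and $f'$ is close to $1$ on $S\setminus\{y\}$. Then $\partial([\fr]\{f',g\})-\xi$ vanishes on $S$ and is a sum of parameter classes elsewhere.\qed

\subsection{An example}
Schr\"oer \cite{Sc} constructed normal proper complex surfaces $X$ with $\mathrm{Pic}(X)=0$. They contain no Cartier curve, so $\CH_0^{LW}(X,X_{\rm sing})$ is free on the regular closed points. On any integral curve in $X$, choose a function with non-zero divisor which is close to $1$ at the points of $X_{\rm sing}$. By the argument above, its divisor dies in $H^2(X,\sK_2)$. So Theorem~\ref{thm:LW} fails for $X$.

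\section{Proof of Theorem~\ref{thm:counter}}
For a smooth complex variety $M$, the Gersten resolution \cite{Ke1} gives a natural isomorphism $H^{p-1}(M,\sK_p)\cong H^{2p-1}(M,\Z(p))$ in either topology. Reduction modulo $2$, followed by Voevodsky's Milnor operation \cite{Vo}, gives a natural map
\[
Q_1:H^{p-1}(M,\sK_p)\to\CH^{p+1}(M)/2.
\]
Over $\mathbb C$, the operation $Q_1$ is a derivation. If $u\in H^1(M,\Z/2(1))$ has Bockstein $v$, then $Q_1u=v^2$ and $Q_1v=0$.

\step1 By Serre's construction \cite[Proposition~6.6]{AH}, there is a smooth projective variety $V$ of dimension $>2p+3$ whose singular cohomology modulo $2$ is $\mathbb F_2[e_1,e_2,\lambda]$ in degrees $\le2p+2$. Here $e_1,e_2$ have degree one and $\lambda$ is the class of an ample line bundle. Embed $V$ projectively normally by a power of this bundle. Let $U$ be the complement of a smooth hyperplane section $\{h=0\}$. By the Lefschetz theorem and the Gysin sequence, the kernel of restriction to $U$ lies in the ideal $(\lambda)$ in these degrees.

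Lift $e_i$ to $u_i\in H^1(V,\Z/2(1))$. Let $\beta$ be the integral Bockstein and $v_i=\beta u_i$. Put
\[
\xi=\beta(u_1u_2)v_1^{p-2}\in H^{p-1}(V,\sK_p).
\]
Modulo $2$, we have $\beta(u_1u_2)=v_1u_2+u_1v_2$, so $Q_1\xi=v_1^{p-1}v_2(v_1+v_2)$. Its topological class is $e_1^{2p-2}e_2^2(e_1^2+e_2^2)$. Hence $Q_1\xi|_U\ne0$.

\step2 Let $\widehat V$ be the affine cone over $V$, and let
\[
X=\{(v,t)\in\widehat V\times\mathbb A^1: t^2-t=h(v)\}.
\]
This is a double cover of $\widehat V$, branched along the smooth divisor $h=-1/4$. It is normal, with singular points $x_0=(0,0)$ and $x_1=(0,1)$. Let $\pi:X_{\rm reg}\to V$ be the projection. Let $\gamma\in H^p_\zar(X,\sK_p)$ be the Mayer-Vietoris boundary of $\pi^*\xi$ for the cover by $X\setminus\{x_0\}$ and $X\setminus\{x_1\}$.

Suppose that $\gamma$ dies in $H^p_\nis(N,\sK_p)$ for an open $N\ni x_0,x_1$. Then $\pi^*\xi=\zeta_0+\zeta_1$ on $N_{\rm reg}$, where $\zeta_i$ extends across $x_i$. Since $p-1\ge1$, the extension vanishes on an \'etale neighborhood $N_i$ of $x_i$. We may assume that $N_i$ has only one point over $X_{\rm sing}$.

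\step3 Identify $U$ with $\{h=1\}\subset\widehat V$, and define
\[
g:U\times\mathbb A^1\to X,\qquad g(v,t)=((t^2-t)v,t).
\]
Put $W=g^{-1}(N_{\rm reg})$ and $W_i=W\times_XN_i$. By homotopy invariance and localization, $\CH^{p+1}(U)/2\to\CH^{p+1}(W)/2$ is onto.

The scheme $W_i$ is the complement of the principal divisor $U\times\{i\}$ in the smooth scheme $(U\times\mathbb A^1)\times_XN_i$. Specialization to this divisor is a left inverse of $\CH^{p+1}(U)/2\to\CH^{p+1}(W_i)/2$. Therefore
\[
\CH^{p+1}(U)/2\xrightarrow{\cong}\CH^{p+1}(W)/2\hookrightarrow\CH^{p+1}(W_i)/2.
\]
As $g^*\zeta_i$ vanishes on $W_i$, we get $g^*Q_1\zeta_i=0$ on $W$ for $i=0,1$. It follows that $Q_1\xi|_U=0$, which contradicts STEP~1.

Finally, the class of a cycle which avoids $X_{\rm sing}$ vanishes on a neighborhood of $X_{\rm sing}$. So $\gamma$ is not such a class in either topology.\qed

\end{document}
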